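\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{con}{Conventions}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ol}{\overline}
\newcommand{\lap}{\partial_z\partial_{\bar z}}

\title[Pointed families and a maximum principle]{Finiteness of pointed families of polarized varieties\\ via a maximum principle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14D06, 14D07, 32Q45}
\keywords{Shafarevich conjecture, families of polarized varieties, rigidity, pluricanonical forms}

\begin{document}

\begin{abstract}
We give a short proof of the finiteness theorem of Javanpeykar--Sun--Zuo for pointed families of polarized varieties with semi-ample canonical bundle. It rests on a maximum principle for fibre integrals of pluricanonical forms, and it shows that a single base point suffices.
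\end{abstract}

\maketitle

\section{Introduction}

Fix an algebraically closed field $k$ of characteristic zero. By the work of Parshin and Arakelov on Shafarevich's conjecture \cite{Par,Ara}, a curve over $k$ carries only finitely many non-isotrivial smooth families of curves of a given genus $g\geq 2$. Families of higher-dimensional varieties may deform, but Javanpeykar--Sun--Zuo \cite{JSZ} showed that finiteness is restored once sufficiently many fibres are prescribed. The purpose of this paper is to give a simpler proof of their theorem.

\subsection{Main result}
Let $U$ be a variety over $k$, possibly singular. Let $V\to U$ be a smooth projective morphism whose fibres are connected, of dimension $d\geq 1$, and have semi-ample canonical bundle. Let $L$ be a relatively ample line bundle on $V$, so that $d$ is the degree of its Hilbert polynomial. Throughout, we assume that \emph{the moduli map is quasi-finite}: for each polarized variety $(F,M)$, only finitely many $u\in U(k)$ admit an isomorphism $F\cong V_u$ under which $M$ and $L_u$ are numerically equivalent. (Section \ref{sec:pol} explains why the hypothesis of \cite{JSZ} has to be read in this way.)

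The following is \cite[Theorem~1.1]{JSZ}.

\begin{theorem}[Weak-Pointed Shafarevich Conjecture]\label{thm:main}
Let $C$ be a smooth connected curve over $k$, with smooth projective model $\ol C$, and let $N\geq 0$ be an integer such that
\[
N\geq \frac{d-1}{2}\Big(2g(\ol C)-2+\#(\ol C\setminus C)\Big).
\]
Given distinct points $c_1,\dots,c_N\in C(k)$ and points $u_1,\dots,u_N\in U(k)$, only finitely many non-constant morphisms $f\colon C\to U$ satisfy $f(c_i)=u_i$ for all $i$.
\end{theorem}

Our argument takes place near one marked point. It therefore also proves the following statement, which is \cite[Conjecture~1.5]{JSZ} and contains all cases of Theorem \ref{thm:main} with $N\geq 1$.

\begin{theorem}[Pointed Shafarevich Conjecture]\label{thm:one}
Let $C$ be a smooth connected curve over $k$, let $c\in C(k)$ and let $u\in U(k)$. Only finitely many morphisms $f\colon C\to U$ satisfy $f(c)=u$.
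\end{theorem}

Here is the idea. By boundedness, it suffices to exclude a family over a product of curves $T\times C$ which is constant along $T\times\{c\}$ and varies along the general $T\times\{z\}$. Such a family carries a relative pluricanonical form which tends to zero at the punctures of $T$, for general $z$. After multiplication by a function of $z$, this form is regular and non-zero over $T\times\{c\}$. A maximum principle on a disc around $c$ (Theorem \ref{thm:max}) shows that it tends to zero at the punctures for $z=c$ as well. For a constant family this is impossible.

\subsection{Relation to earlier work}
Like \cite{JSZ}, we take from the literature the boundedness of maps from a curve to $U$, the positivity of direct images of pluricanonical sheaves, and Griffiths's curvature formula. We also use semistable reduction over a curve. What changes is the proof of rigidity.

\begin{enumerate}
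\item The proof in \cite{JSZ} resolves the singularities of $U$, studies logarithmic deformations of maps whose base points may meet the exceptional locus, and builds a pointed Viehweg--Zuo Higgs sheaf on a ramified cover of a compactification. It needs the extension of Hodge bundles across the boundary to compute degrees, and Deng's generic Torelli theorem \cite{Deng} to know that this sheaf is non-zero. None of these steps occurs in our proof of rigidity. Its Hodge-theoretic part concerns smooth fibres over a disc, and the singularities of $U$ play no role.

\item Javanpeykar--Lu--Sun--Zuo \cite{JLSZ} deduced Theorem \ref{thm:one}, for $u$ outside a proper closed subset of $U$, from Deng's theorem on pseudo-Kobayashi hyperbolicity. This does not give Theorem \ref{thm:main}, as all the $u_i$ may lie in that subset. We borrow from them the idea of concluding with Liouville's theorem on the parameter curve.

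\item The cyclic cover and the comparison of connecting homomorphisms in Lemma \ref{lem:hodge} are due to Viehweg--Zuo \cite[\S3]{VZ01}. Weighted combinations of the norms of iterated Kodaira--Spencer classes were used to construct negatively curved Finsler metrics in \cite{Sch,TY,BPW,Deng}. We combine this device with Ahlfors's proof of the Schwarz lemma \cite{Ahl}. To our knowledge, the resulting maximum principle and its use for rigidity are new.
\end{enumerate}

\subsection{A remark on polarizations}\label{sec:pol}
In \cite{JSZ}, quasi-finiteness is phrased in terms of isomorphism of line bundles rather than numerical equivalence. Taken literally, this would make the theorem false. Indeed, let $F$ be a curve of genus at least two whose Jacobian contains an elliptic curve $E$, let $U\cong E$ be a translate of $E$ in $\mathrm{Pic}^1(F)$, and polarize $F\times U$ by a Poincar\'e bundle. Since $\mathrm{Aut}(F)$ is finite, each isomorphism class of pairs occurs finitely often. Yet infinitely many of the maps $[n]\colon E\to E$ agree on any given finite set of torsion points.

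The numerical reading, which corresponds to Viehweg's moduli space $P_h$ \cite[\S7.6]{Vie}, is the one on which \cite{JSZ} relies: that paper identifies polarized curves of a given degree with curves, and uses that $V\to U$ has maximal variation. It is made explicit in \cite[Theorem~E]{JLSZ}. The two readings agree for canonical polarizations, and whenever the fibres satisfy $H^1(V_u,\mathcal O)=0$.

\begin{con}
Varieties are integral and quasi-projective. Base curves are smooth and connected, and $\ol C$ is the smooth projective model of $C$. A \emph{family} is a smooth projective morphism with connected fibres of dimension $d\geq1$. In Sections \ref{sec:inputs} and \ref{sec:rigidity} we take $k=\CC$.
\end{con}

\section{Boundedness, positivity and semistable models}\label{sec:inputs}

This section collects the known results that we need. They are formulated in birational terms, so we first record a standard consequence of quasi-finiteness.

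\begin{lemma}\label{lem:var}
A birational equivalence class contains $V_u$ for at most countably many $u\in U(\CC)$.
\end{lemma}

\begin{proof}
Fix a fibre $F$, and choose a birational map $V_u\dashrightarrow F$ whenever there is one. These maps are isomorphisms in codimension one \cite[Corollary~3.54]{KM}, so they identify the N\'eron--Severi groups. Suppose that $L_u$ and $L_{u'}$ give the same element of the countable group $\mathrm{NS}(F)$. Then the transform of $L_{u'}$ on $V_u$ is numerically equivalent to $L_u$, hence ample, and so $V_u\dashrightarrow V_{u'}$ is an isomorphism. For given $u$, this happens for only finitely many $u'$.
\end{proof}

Thus $V$ has maximal variation over every subvariety of $U$, and its pull-back along a non-constant map from a curve is not birationally isotrivial.

\subsection{Boundedness}
The next result is \cite[Theorem~6.2(ii)]{VZ02}, in the form given in \cite[\S1.2]{JLSZ}; see also \cite{AT}.

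\begin{theorem}[Boundedness]\label{thm:bounded}
Let $W$ be a variety carrying a family of maximal variation whose fibres have semi-ample canonical bundle, and let $\ol W$ be a projective compactification. There is a closed subset $W'\subsetneq W$ such that, for each curve $C$, the morphisms $f\colon\ol C\to\ol W$ with $f(C)\subset W$ and $f(C)\not\subset W'$ have bounded degree.
\end{theorem}

Apply this to $U$, then to the components of the exceptional subset, and so on. It follows that, for fixed $C$, all morphisms $C\to U$ extend to morphisms $\ol C\to\ol U$ of bounded degree.

\subsection{Positivity}

\begin{theorem}[Kawamata, Viehweg]\label{thm:pos}
Let $\pi\colon S\to B$ be a surjective morphism with connected fibres from a smooth projective variety to a projective curve. Suppose that $\pi$ is not birationally isotrivial and that its general fibre has semi-ample canonical bundle. Then $\pi_*\omega_{S/B}^{\nu}$ is non-zero and ample for some $\nu\geq2$. If $\pi$ is semistable of relative dimension one, then one may take $\nu=2$.
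\end{theorem}

Indeed, $\pi_*\omega_{S/B}^\nu$ has positive degree for some $\nu\geq 2$ by \cite[Theorem~1.1]{Kaw}, and it is ample for every such $\nu$ by \cite[Proposition~2.7]{VZ01}. For semistable curves, positivity of the degree for $\nu=2$ is classical. On the relatively minimal model this degree is $\lambda+K_{S/B}^2$ in genus at least two and $2\lambda$ in genus one, where $\lambda=\deg\pi_*\omega_{S/B}>0$ and $K_{S/B}^2\geq0$.

If $D$ is a divisor on $B$, then $\mathrm{Sym}^n(\pi_*\omega_{S/B}^\nu)(-D)$ is globally generated for large $n$, and its multiplication map to $(\pi_*\omega_{S/B}^{n\nu})(-D)$ is non-zero. Hence
\begin{equation}\label{eq:section}
H^0\big(S,\omega_{S/B}^m(-\pi^*D)\big)\neq0\quad\text{for some } m\geq1.
\end{equation}

\subsection{Semistable models}\label{sec:ss}
Let $X\to T\times C$ be a family over a product of curves. Apply semistable reduction \cite{KKMS} in the direction of $T$, over an algebraic closure of $\CC(C)$, and spread out. Only the ramification indices over $\ol T\setminus T$ matter for the base change, so we may choose it to be defined over $\CC$. We obtain the following.

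After replacing $T$ and $C$ by finite covers, there are a dense open $C^\circ\subset C$, a smooth variety $\ol X$ and a projective morphism $\ol X\to\ol T\times C^\circ$ which agrees with $X$ over $T\times C^\circ$, and which has the form
\begin{equation}\label{eq:ss}
(x_0,\dots,x_d,z)\longmapsto(t,z)=(x_0\cdots x_r,\,z),\qquad 0\leq r\leq d,
\end{equation}
in local analytic coordinates at each point over $(\ol T\setminus T)\times C^\circ$. We call $\ol X$ a \emph{semistable model}.

\section{Rigidity of pointed families}\label{sec:rigidity}

For a family $X\to B$ and a section $s$ of $\omega_{X/B}^m$ with $m\geq1$, consider the Narasimhan--Simha integral \cite{NS}
\[
H_s(b)=\int_{X_b}|s|^{2/m}.
\]
It is a continuous function of $b\in B$. We first prove a maximum principle for $H_s$, and then deduce rigidity (Theorem \ref{thm:rigid}).

\subsection{The maximum principle}
Let $B$ be a curve, let $\pi\colon X\to B$ be a family, and let $s\in H^0(X,\omega_{X/B}^m)$. Let $z$ be a holomorphic coordinate on an analytic open subset $W\subset B$ which contains the closed unit disc $\Delta=\{|z|\leq1\}$. Write $A=\{\frac12\leq|z|\leq1\}$.

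\begin{lemma}\label{lem:hodge}
Suppose that $s\neq0$. There are a finite set $\Sigma\subset B$ and smooth functions $h_0,\dots,h_d\geq0$ on $W\setminus\Sigma$ with the following properties.
\begin{enumerate}
\item The function $h_0$ equals $H_s$.
\item At a point where $h_j>0$, we have $h_0,\dots,h_{j-1}>0$ and
\[
\lap\log h_j\geq\frac{h_j}{h_{j-1}}-\frac{h_{j+1}}{h_j}.
\]
Here $h_{d+1}=0$, and the first fraction is omitted if $j=0$.
\item Each $h_j$ is bounded on $\Delta\setminus\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\omega=\omega_{X/B}$. Let $\mu\colon Z\to X$ be a projective resolution of a component of the cover obtained by taking an $m$-th root of $s$. Thus $\mu^*s=\tau^m$ for a section $\tau$ of $\mu^*\omega$. The morphism $q=\pi\circ\mu$ is smooth over the complement of a finite set $\Sigma\subset B$. Give $Z$ the K\"ahler metric induced by a projective embedding.

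On $W\setminus\Sigma$ we have the Hodge bundles $E^j=R^jq_*\Omega^{d-j}_{Z/B}$. Their Hodge metric is the $L^2$-norm of harmonic representatives. The Higgs field $\theta\colon E^j\to E^{j+1}$ in the direction $\partial_z$ is, up to sign, the connecting homomorphism of
\begin{equation}\label{eq:taut}
0\longrightarrow\Omega^{p-1}_{Z/B}\xrightarrow{\ dz\wedge\ }\Omega^p_Z\longrightarrow\Omega^p_{Z/B}\longrightarrow0,\qquad p=d-j.
\end{equation}
By Griffiths's curvature formula \cite[Chapter~II]{Gri}, a holomorphic section $e$ of $E^j$ satisfies, away from its zeros,
\begin{equation}\label{eq:griffiths}
\lap\log\|e\|^2\geq\frac{\|\theta^*e\|^2-\|\theta e\|^2}{\|e\|^2}.
\end{equation}
Let $e_0$ be the section of $E^0$ obtained from $\tau$ via $\mu^*\omega\to\Omega^d_{Z/B}$. Put $e_j=\theta^je_0$ and $h_j=\|e_j\|^2$. By change of variables, $h_0$ is a positive constant times $H_s$; dividing all the $h_j$ by this constant gives (1). For $j\geq1$ we have
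\[
\|e_j\|^2=\langle e_{j-1},\theta^*e_j\rangle\leq\|e_{j-1}\|\,\|\theta^*e_j\|,
\]
so that (2) follows from \eqref{eq:griffiths}.

To prove (3), we use that $\pi$ is smooth over all of $W$. The analogue of \eqref{eq:taut} for $X$, tensored with $\omega^{-1}$, is therefore exact on $X_W=\pi^{-1}(W)$. Starting from the section $\alpha_0=1$ of $\Omega^d_{X/B}\otimes\omega^{-1}$, the connecting homomorphisms produce classes
\[
\alpha_j\in H^j\big(X_W,\Omega^{d-j}_{X/B}\otimes\omega^{-1}\big).
\]
Over $W\setminus\Sigma$, the operation $\alpha\mapsto\tau\cdot\mu^*\alpha$ maps the twisted sequences for $X$ to the sequences \eqref{eq:taut}. It sends $\alpha_0$ to $e_0$, and hence $\alpha_j$ to $\pm e_j$.

Choose a Dolbeault representative of $\alpha_j$, and lift it to a smooth $\omega^{-1}$-valued $(d-j,j)$-form $\beta_j$ on $X_W$. Then $\tau\cdot\mu^*\beta_j$ is a smooth form on the whole of $q^{-1}(W)$. For $z\notin\Sigma$, its restriction to $Z_z$ is $\bar\partial$-closed and represents $\pm e_j(z)$. The harmonic representative has the least $L^2$-norm in its class, so
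\[
\|e_j(z)\|^2\leq\mathrm{vol}(Z_z)\cdot\max_{q^{-1}(\Delta)}|\tau\cdot\mu^*\beta_j|^2,\qquad z\in\Delta\setminus\Sigma.
\]
As $q^{-1}(\Delta)$ is compact and $\mathrm{vol}(Z_z)$ does not depend on $z$, this proves (3).
\end{proof}

The point of the next result is that its constant is independent of $X$ and $s$.

\begin{theorem}[Maximum Principle]\label{thm:max}
We have $H_s(0)\leq e^{2d(d+1)}\max_A H_s$.
\end{theorem}

\begin{proof}
We may assume that $s\neq0$. Take $\Sigma$ and the $h_j$ from Lemma \ref{lem:hodge}, and put
\[
\rho=1-|z|^2,\qquad P(z)=\prod_{a\in\Sigma\cap\Delta}(z-a),\qquad b_j=d(d+1)-j(j-1),\qquad K=2b_1.
\]
Then $b_1,\dots,b_d>0$, $b_{d+1}=0$ and $b_j-b_{j+1}=2j$. Fix $\varepsilon>0$ and define
\[
w_j=\frac{\rho^{2j}h_j}{b_1\cdots b_j}\,e^{K|z|^2}|P|^\varepsilon,\qquad 0\leq j\leq d.
\]
By Lemma \ref{lem:hodge}(3), these functions extend continuously to $\Delta$, with value zero on $\Sigma\cap\Delta$. Choose $j$ and $z_0\in\Delta$ such that $w_j(z_0)$ is maximal among all indices and all points. This value is positive, so $z_0\notin\Sigma$ and $h_j(z_0)>0$.

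We claim that $j=0$ and $z_0\in A$. If $|z_0|=1$ this is clear, since $\rho(z_0)=0$. Suppose that $|z_0|<1$. Comparing $w_j$ with its neighbours gives, at $z_0$,
\[
\frac{h_{j+1}}{h_j}\leq\frac{b_{j+1}}{\rho^2},\qquad\text{and}\qquad\frac{h_j}{h_{j-1}}\geq\frac{b_j}{\rho^2}\quad\text{if } j\geq1.
\]
(For $j=d$, both sides of the first inequality are zero.) Now $\lap\log\rho=-\rho^{-2}$, and $\log|P|$ is harmonic near $z_0$. If $j\geq1$, then Lemma \ref{lem:hodge}(2) yields, at $z_0$,
\[
0\geq\lap\log w_j\geq K+\frac{b_j-b_{j+1}-2j}{\rho^2}=K,
\]
which is absurd. So $j=0$, and the same computation gives $0\geq K-b_1/\rho^2$. Hence $\rho(z_0)^2\leq\frac12$, which forces $|z_0|\geq\frac12$. This proves the claim.

For $z\in\Delta\setminus\Sigma$, the inequality $w_0(z)\leq w_0(z_0)$ now implies that
\[
H_s(z)\,|P(z)|^\varepsilon\leq e^K\max_AH_s\cdot\max_\Delta|P|^\varepsilon.
\]
Let $\varepsilon\to0$, and then let $z\to0$.
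\end{proof}

\subsection{Deformations with one fixed fibre}
We return to the family $V\to U$.

\begin{theorem}[Pointed Rigidity]\label{thm:rigid}
Let $T$ and $C$ be curves, let $c\in C$, and let $f\colon T\times C\to U$ be a morphism which maps $T\times\{c\}$ to a point $u$. Then $f(t,z)$ does not depend on $t$.
\end{theorem}

\begin{proof}
Suppose otherwise, so that $f(\cdot,z)$ is non-constant for all but finitely many $z\in C$. Let $X\to T\times C$ be the pull-back of $V$. We are free to shrink $T$, and to replace $T$ and $(C,c)$ by finite covers. Thus we may assume that $D=\ol T\setminus T$ is non-empty, that there is a semistable model $\ol X\to\ol T\times C^\circ$, and that $f(\cdot,z)$ is non-constant for all $z\in C^\circ$. We do not require $c$ to lie in $C^\circ$. Write $\omega$ for the relative canonical bundles of $X$ and $\ol X$, and $\Gamma\subset\ol X$ for the pull-back of the divisor $D$.

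\smallskip
\emph{Step 1: the choice of a form.} For each $z\in C^\circ$, Lemma \ref{lem:var} and \eqref{eq:section}, applied to $\ol X_z\to\ol T$, give an $m\geq1$ such that $\omega^m(-\Gamma)$ has a non-zero section on $\ol X_z$. For fixed $m$, this is a Zariski closed condition on $z$. As $C^\circ$ is uncountable, a single $m$ works for all $z$, and hence also for the generic point. After shrinking $C^\circ$, we obtain a non-zero section $s\in H^0(\ol X,\omega^m(-\Gamma))$.

View $s$ as a rational section of $\omega^m$ on $X$, and let $z\in\CC(C)$ be a uniformizer at $c$. The preimage of $T\times\{c\}$ in $X$ is the prime divisor $T\times V_u$, along which $z$ vanishes to order one. Multiply $s$ by a suitable integer power of $z$, and remove the zeros and poles of $z$ from $C^\circ$. Then $s$ still vanishes along $\Gamma$, it is regular over $T\times(C^\circ\cup\{c\})$, and its restriction to $T\times V_u$ is not zero. This restriction is a non-zero holomorphic map
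\[
\sigma\colon T\longrightarrow H^0(V_u,\omega_{V_u}^m).
\]
Rescale $z$ so that it is a coordinate near a closed unit disc $\Delta\subset C^\circ\cup\{c\}$ centred at $c$. The annulus $A\subset\Delta$ is then a compact subset of $C^\circ$.

\smallskip
\emph{Step 2: decay over the annulus.} Cover the preimage of $D\times A$ in $\ol X$ by finitely many charts \eqref{eq:ss}, with $|x_i|<1$, on each of which
\[
s=t\,\varphi\cdot\Big(\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_r}{x_r}\wedge dx_{r+1}\wedge\dots\wedge dx_d\Big)^{\otimes m}
\]
for a bounded function $\varphi$. By properness, these charts cover the fibres over $(t,z)$ for all $z\in A$ and all $t$ close to $D$. On such a fibre, $x_1,\dots,x_d$ are coordinates in the chart, and $|t|<|x_i|<1$ for $1\leq i\leq r$. So the chart contributes $O\big(|t|^{2/m}(-\log|t|)^r\big)$ to $H_s(t,z)$, uniformly in $z$. Therefore
\[
\max_{z\in A}H_s(t,z)\longrightarrow0\qquad\text{as } t\to D.
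\]

\emph{Step 3: decay at the centre.} For each $t\in T$, apply Theorem \ref{thm:max} to the family over $\{t\}\times(C^\circ\cup\{c\})$. This gives
\[
\int_{V_u}|\sigma(t)|^{2/m}=H_s(t,c)\leq e^{2d(d+1)}\max_{z\in A}H_s(t,z)\longrightarrow0\qquad\text{as } t\to D.
\]
On the finite-dimensional space $H^0(V_u,\omega_{V_u}^m)$, the function $v\mapsto\int|v|^{2/m}$ is continuous, homogeneous of degree $2/m$, and positive away from the origin. Hence $\sigma(t)\to0$ as $t\to D$. Thus $\sigma$ extends holomorphically to the compact curve $\ol T$ and vanishes on $D\neq\emptyset$. It follows that $\sigma=0$, contradicting Step 1.
\end{proof}

\subsection{Families of curves}
For $d=1$, Theorem \ref{thm:main} allows $N=0$ on every curve $C$. To cover this case we recall Arakelov's rigidity argument \cite{Ara}.

\begin{proposition}[Arakelov]\label{prop:curves}
Suppose that $d=1$. Let $T$ and $C$ be curves, and let $f\colon T\times C\to U$ be a morphism such that every $f(t,\cdot)$ is non-constant. Then $f(t,z)$ does not depend on $t$.
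\end{proposition}

\begin{proof}
By Section \ref{sec:ss}, with the roles of $T$ and $C$ exchanged, we may assume that the pull-back of $V$ has a semistable model $\pi\colon\ol X\to T^\circ\times\ol C$. Put $D=T^\circ\times(\ol C\setminus C)$, and let $\omega$ be the relative canonical bundle. By \eqref{eq:ss}, there is an exact sequence of vector bundles
\[
0\longrightarrow\omega^{-1}\longrightarrow T_{\ol X}(-\log\pi^*D)\longrightarrow\pi^*T_{T^\circ\times\ol C}(-\log D)\longrightarrow0.
\]
Restrict it to the surface $S=\ol X_t$, where $t\in T^\circ$. A tangent vector $\partial_t$ of $T^\circ$ at $t$ defines a section of the last term on $S$. Its coboundary $\xi\in H^1(S,\omega_{S/\ol C}^{-1})$ restricts on each smooth fibre to the Kodaira--Spencer class of $\partial_t$. Cup product with $\xi$ is a homomorphism
\[
\pi_*\omega_{S/\ol C}^2\longrightarrow R^1\pi_*\omega_{S/\ol C}=\mathcal O_{\ol C},
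\]
and it vanishes because its source is ample (Theorem \ref{thm:pos}). By Serre duality on the fibres, all these Kodaira--Spencer classes are zero. So, for each $z\in C$, the curves over $T^\circ\times\{z\}$ are mutually isomorphic, and $f(\cdot,z)$ is constant by Lemma \ref{lem:var}.
\end{proof}

\section{Proof of the finiteness theorems}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:one}]
We may assume that $k=\CC$. Indeed, the given data and any sequence of distinct morphisms are defined over a countable algebraically closed subfield of $k$, which embeds into $\CC$. Quasi-finiteness of the moduli map is unaffected by these changes of field.

By Theorem \ref{thm:bounded}, the morphisms $C\to U$ are points of a finite type scheme parametrizing morphisms $\ol C\to\ol U$ of bounded degree. On this scheme the conditions ``$f(C)\subset U$'', ``$f(c)=u$'' and ``$f$ is non-constant'' are constructible, and an infinite constructible set contains a smooth locally closed curve. So, if infinitely many morphisms $C\to U$ sent $c$ to $u$, there would be a curve $T$ and a morphism $T\times C\to U$ parametrizing pairwise distinct such morphisms. This contradicts Theorem \ref{thm:rigid}. We have proved Theorem \ref{thm:one}, and with it Theorem \ref{thm:main} for $N\geq1$.

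Now let $N=0$, so that $d=1$ or $2g(\ol C)-2+\#(\ol C\setminus C)\leq0$. If $d=1$, we apply the same argument to the non-constant morphisms, using Proposition \ref{prop:curves} in place of Theorem \ref{thm:rigid}. In the remaining case, $C$ is $\mathbb P^1$, $\mathbb A^1$, $\mathbb G_m$ or an elliptic curve. It therefore has an endomorphism $\phi$ of degree greater than one with a fixed point $c$. If $f\colon C\to U$ were non-constant, then the morphisms $f\circ\phi^n$ would be pairwise distinct and would all send $c$ to $f(c)$. This is excluded by Theorem \ref{thm:one}, so there is no such $f$.
\end{proof}

\end{document}
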